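\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\us}{\mathbb{S}^2}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Anomalous decay of perturbations of small steady Navier--Stokes flows in exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large time decay rates for perturbations of a small steady Navier--Stokes flow in a 3d exterior domain, with the fluid at rest at infinity. By the work of Borchers and Miyakawa, perturbations obey the decay rates of the Stokes equation in $L^q$, $q<\infty$, if the flow is small depending on $q$. In $L^\infty$ these rates were known only with a small loss. We show that the loss is real whenever the net force $b$ is nonzero. The Stokes rates hold exactly for $q<3/\nu$, where $\nu=\frac{7|b|^2}{3840\pi^2}+O(|b|^4)$. In $L^\infty$ the decay is slower by the factor $t^{\nu/2}$, for both the linearized and the nonlinear equation. The exponent $\nu$ comes from an eigenvalue of the linearization around the Landau solution. It also gives the optimal remainder in the theorem of Miura and Tsai on point singularities.
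\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Consider a smooth exterior domain $\Omega=\R^3\setminus\overline{\mathcal O}$, where $0\in\mathcal O$ and $\overline{\mathcal O}\subset B_1$. Let $w\in C^\infty(\overline\Omega)$ be a steady flow,
\begin{equation}\label{steady}
-\Delta w+w\cdot\nabla w+\nabla\varpi_w=f,\qquad \dv w=0,
\end{equation}
driven by its boundary values and by a force $f$ with bounded support. We assume throughout that $w$ has no flux through large spheres, and that
\begin{equation}\label{small}
|x||w(x)|+|x|^2|\nabla w(x)|\le\delta\qquad\text{in }\Omega
\end{equation}
for a small $\delta>0$. Such flows exist for small data with no flux, see \cite{Finn,BM,Galdi}. A perturbation $u$ of $w$ evolves by
\begin{equation}\label{pert}
\begin{split}
&\partial_tu-\Delta u+w\cdot\nabla u+u\cdot\nabla w+u\cdot\nabla u+\nabla\varpi=0,\qquad\dv u=0,\\
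&u|_{\partial\Omega}=0,\qquad u|_{t=0}=a.
\end{split}
\end{equation}
Let $\pr$ be the Helmholtz projection and let $Lu=\pr(-\Delta u+w\cdot\nabla u+u\cdot\nabla w)$, with the Dirichlet condition. We write $T(t)=e^{-tL}\pr$ for the linearized evolution. When $w=0$ this is the Stokes semigroup, and by \cite{Iwashita,Chen,MS}
\begin{equation}\label{stokesrate}
\|T(t)a\|_{q}\le C\,t^{-\frac32(\frac1p-\frac1q)}\|a\|_{p},\qquad 1<p\le q\le\infty,\quad p<\infty.
\end{equation}

The stability of $w$ has been studied since the work of Heywood \cite{Heywood} and Masuda \cite{Masuda}. The difficulty in obtaining rates is that the decay in \eqref{small} is critical for the scaling of the equation. Kozono and Ogawa \cite{KO} treated flows with $w\in L^3$ and $\nabla w\in L^{3/2}$, a class which excludes a nonzero net force. Under \eqref{small}, Borchers and Miyakawa \cite{BM} proved \eqref{stokesrate} for $q<\infty$, provided $\delta$ is small \emph{depending on $p$ and $q$}. They also proved nonlinear stability for small data in $L^{3,\infty}$. We refer to \cite{KY,Yamazaki,Koba} for extensions, and to \cite{KP,HS,LZZ,BP} for related results in the whole space.

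In $L^\infty$ these methods give, for data in $L^{3,\infty}$,
\begin{equation}\label{loss}
\|u(t)\|_\infty=O(t^{-\frac12+\theta}),\qquad\theta>0,
\end{equation}
and the admissible $\delta$ shrinks with $\theta$. To our knowledge it has remained open whether \eqref{stokesrate} holds up to $q=\infty$ for a fixed small flow, and whether one can take $\theta=0$ in \eqref{loss}.

The answer depends on the net force $b\in\R^3$,
\begin{equation}\label{force}
b_i=\int_{|x|=R}\big(w_iw_j+\varpi_w\delta_{ij}-\partial_jw_i-\partial_iw_j\big)n_j\,d\sigma,
\end{equation}
which is independent of $R$ for large $R$. The Landau solution $U^b$ is the $-1$-homogeneous steady flow driven by the point force $b$ at the origin. Choose coordinates with $b=|b|e$, $e=(0,0,1)$, and put $r=|x|$, $\omega=x/r$, $\xi=\omega\cdot e$. Then (see \cite{KS})
\begin{equation}\label{landau}
U^b(x)=\frac2r\Big[\frac{\eps(e-\xi\omega)}{1-\eps\xi}+\Big(\frac{1-\eps^2}{(1-\eps\xi)^2}-1\Big)\omega\Big],\qquad |b|=16\pi\eps+O(\eps^3).
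\end{equation}
Korolev and \v Sver\'ak \cite{KS} proved that for each $\gamma\in(1,2)$ and $\delta$ small depending on $\gamma$, one has $w=U^b+O(|x|^{-\gamma})$. We use the case
\begin{equation}\label{KS}
|w(x)-U^b(x)|\le C|x|^{-7/4}\qquad\text{in }\Omega.
\end{equation}
In particular $\eps\le C\delta$.

We show that both questions have a negative answer as soon as $b\ne0$, and we find the correct rates. They involve two exponents, which depend only on $|b|$ and satisfy
\begin{equation}\label{exponents}
\nu=\frac7{15}\eps^2+O(\eps^4),\qquad \kappa=\frac85\eps^2+O(\eps^4).
\end{equation}
For $t\ge2$ put
\begin{equation}\label{Theta}
\Theta_q(t)=\begin{cases}t^{3/(2q)}&\text{if }3/q>\nu,\\ t^{\nu/2}(\log t)^{1/q}&\text{if }3/q=\nu,\\ t^{\nu/2}&\text{if }3/q<\nu.\end{cases}
\end{equation}
Let $\|T(t)\|_{p\to q}$ be the supremum of $\|T(t)a\|_q/\|a\|_p$ over smooth, compactly supported, divergence free fields $a\neq0$ in $\Omega$.

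\begin{theorem}\label{ThLin}
There exists $\delta_0=\delta_0(\Omega)>0$ such that the following holds if $\delta\le\delta_0$.

\medskip\noindent
(I) For $1\le p\le4$, $t>0$ and $x\in\Omega$,
\begin{equation}\label{pointwise}
|T(t)a(x)|\le C\,t^{-\frac3{2p}}\Big(1+\frac{\sqrt t}{|x|}\Big)^{\nu}\|a\|_p.
\end{equation}

\noindent
(II) For $1\le p<\infty$, $\max\{p,2\}\le q\le\infty$ and all large $t$,
\begin{equation}\label{twosided}
C^{-1}t^{-\frac3{2p}}\Theta_q(t)\le\|T(t)\|_{p\to q}\le C\,t^{-\frac3{2p}}\Theta_q(t).
\end{equation}
The lower bound also holds for $p=q=\infty$.
\end{theorem}

The same exponent governs the nonlinear problem.

\begin{theorem}\label{ThNon}
Let $\delta\le\delta_0$ and $7/4\le p\le3$. Put $\|a\|_*=\|a\|_{L^{3,\infty}}+\|a\|_{L^{p,\infty}}$.

\medskip\noindent
(I) If $\pr a=a$ and $\|a\|_*$ is small, then \eqref{pert} has a global mild solution, and
\begin{equation}\label{nonupper}
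|u(x,t)|\le C\,t^{-\frac3{2p}}\Big(1+\frac{\sqrt t}{|x|}\Big)^{\nu}\|a\|_*\qquad\text{for }t\ge1.
\end{equation}

\noindent
(II) There is a smooth divergence free field $a_*$, vanishing near $\partial\Omega$ and with $|a_*|\le C|x|^{-3/p}$, such that for every small $\eta>0$ the solution with $a=\eta a_*$ satisfies
\begin{equation}\label{nonlower}
0<\limsup_{t\to\infty}\,t^{\frac3{2p}-\frac\nu2}\|u(t)\|_\infty<\infty.
\end{equation}
\end{theorem}

Our last result concerns steady flows near an isolated singularity.

\begin{theorem}\label{ThSing}
There exists $\delta_1>0$ with the following property. Let $u$ be a smooth solution of \eqref{steady} with $f=0$ in $B_2\setminus\{0\}$. Suppose that $|u(x)|\le\delta_1/|x|$, and let $b$ be the net force of $u$. Then
\begin{equation}\label{singexp}
u=U^b+h_\perp+h_\parallel+O(|x|^{1/2})\qquad\text{as }x\to0.
\end{equation}
Here $h_\perp$ lies in a two dimensional space of fields homogeneous of degree $-\nu$, and $h_\parallel$ lies in a one dimensional space of fields homogeneous of degree $\kappa$. These spaces depend only on $b$. Conversely, for each small $b$, every small pair $(h_\perp,h_\parallel)$ occurs for some such solution.
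\end{theorem}

\begin{remark}
\begin{enumerate}
\item If $b=0$, then $\nu=0$ and the Stokes rates hold for all exponents in (II) of Theorem \ref{ThLin}. If $b\neq0$, they hold if and only if $q<3/\nu$. In particular, however small the flow is, $T(t)$ is unbounded as $t\to\infty$ on $L^p$ for $3/\nu\le p\le\infty$. There is no loss at the other endpoint $p=1$. For example, $\|T(t)\|_{1\to2}$ is comparable to $t^{-3/4}$.

\item Taking $p=3$ in Theorem \ref{ThNon}, we see that the best exponent in \eqref{loss} is $\theta=\nu/2$. Let $b\ne0$. With $p$ slightly below $3$ we get arbitrarily small data in $L^3$ for which $t^{1/2}\|u(t)\|_\infty$ is unbounded. With $p$ slightly below $2$ we get arbitrarily small data of finite energy for which $t^{3/4}\|u(t)\|_\infty$ is unbounded.

\item Miura and Tsai \cite{MT} proved that $u-U^b=O(|x|^{1-3/q})$ for each $q\in(1,3)$, if $\delta_1$ is small depending on $q$. By Theorem \ref{ThSing} the endpoint $q=3$ fails: for $b\ne0$ the difference $u-U^b$ is unbounded unless $h_\perp=0$.

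\item The coefficients in \eqref{exponents} have a formal precursor. For a sphere at small Reynolds number $\mathrm{Re}$ one has $|b|\approx6\pi\,\mathrm{Re}$, hence $\kappa\approx\frac9{40}\mathrm{Re}^2$. This is the coefficient of $\log\mathrm{Re}$ in the drag formula of Proudman and Pearson \cite{PP}. Brenner and Cox \cite{BC} extended that formal expansion to bodies of general shape, and to our knowledge the numbers $31$ and $7$ of \eqref{M2} first appeared in their logarithmic term. We derive them independently, as exponents of exact solutions.

\item We do not treat large flows or the range $q<2$. The data used for the lower bounds live at distance comparable to $\sqrt t$ from the body, and we do not determine the exact rate for a fixed compactly supported datum.
\end{enumerate}
\end{remark}

The source of the loss in \eqref{loss} is easy to locate. A bounded perturbation interacts with $w$ to produce a stress of size $\delta/|y|$. Its contribution to the velocity near the body is estimated by
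\[
\int_{1<|y|<\sqrt t}\frac1{|y|^2}\,\frac{\delta}{|y|}\,dy\sim\delta\log t,
\]
and iteration turns this into $t^{C\delta}$. Estimates of this kind cannot tell whether the true correction amplifies or damps the perturbation.

A scalar example shows what is needed. Consider
\[
\partial_t\varphi=\Delta\varphi+\frac{\nu(1-\nu)}{|x|^2}\varphi,\qquad|\nu|\ll1.
\]
The potential turns the constant steady solution of the heat equation into $|x|^{-\nu}$. In the region $|x|\ll\sqrt t$ a solution is nearly steady, so it is modified by the factor $(\sqrt t/|x|)^\nu$. Bounds of the form \eqref{pointwise} are well known for such operators, see \cite{DS,MiS}. For the Navier--Stokes system we must therefore find what becomes of the three constant vector fields when the Stokes operator is perturbed by $U^b$.

For this we use the idea of Jia and \v Sver\'ak \cite{JS}. They regard the steady equation linearized at $U^b$ as a dynamical system in $\log r$, and compute to second order in $\eps$ how a multiple eigenvalue of the Stokes system splits, by reduction to the unperturbed eigenspace. They do this for the fields of degree $-2$, which determine the far field of $w$, and find that no mode decays more slowly than before. We apply the idea to the fields of degree $0$, which do not appear in the far field of $w$. The triple eigenvalue splits into $-\nu,-\nu,\kappa$, so that a slow stream is damped on its way towards the body if it is parallel to $b$, and amplified if it is perpendicular to $b$. We carry out the reduction with the Stokes kernel, so that no theorem of \cite{JS} is needed.

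Sections \ref{sec:eq} and \ref{sec:spec} treat the linearization at $U^b$. Section \ref{sec:ext} transfers the result to steady problems in $\Omega$, uniformly in the length scale. Section \ref{sec:semi} deduces the time dependent results. The eigenvalues are computed in Sections \ref{sec:comp1} and \ref{sec:comp2}.

\subsection{Notations}
We write $U=U^b$, $\Omega_R=\Omega\cap B_R$, and
\[
D_R=\{R<|x|<2R\},\qquad D_R'=\{R/2<|x|<4R\}.
\]
The subscript $\sigma$ indicates divergence free fields. Constants in $\lesssim$ are absolute in Sections \ref{sec:dyn}, \ref{sec:comp1} and \ref{sec:comp2} and in Lemma \ref{LemWhole}. Elsewhere they may depend on $\Omega$, $w$ and the Lebesgue exponents, but not on $x$, $t$, $R$ or the data. All smallness conditions on $\delta$ depend only on $\Omega$. Note that $|x|\gtrsim1$ in $\Omega$.

\section{Main equations}\label{sec:eq}

For a field $W$ put $Q_Wv=W\otimes v+v\otimes W$. We write $\cL_Wv=g$ if
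\begin{equation}\label{LW}
-\Delta v+\dv Q_Wv+\nabla\varpi=g,\qquad\dv v=0
\end{equation}
in the sense of distributions, for some pressure $\varpi$. We write $\cL_W^*v=g$ for the adjoint system, in which $\dv Q_Wv$ is replaced by $-(\nabla v+\nabla v^T)W$.

\subsection{The dynamical system in $\log r$}\label{sec:dyn}

Let $X_\beta$ and $Z$ be the spaces of Borel functions on $\R^3\setminus\{0\}$ with the norms
\[
\|v\|_{X_\beta}=\sup_x\frac{|v(x)|}{|x|^\beta},\qquad\|v\|_Z=\sup_x\frac{|v(x)|}{|x|^{-1/2}+|x|^{1/2}}.
\]
Let $\Gamma(x)=(I+\omega\otimes\omega)/(8\pi r)$ be the Stokes fundamental matrix. For a symmetric tensor field $F$, the system
\begin{equation}\label{stokesF}
-\Delta v+\nabla\varpi=-\dv F,\qquad\dv v=0
\end{equation}
is formally solved by $v=\Sigma*F$, where $(\Sigma F)_i=-\partial_k\Gamma_{ij}F_{jk}$. Explicitly,
\begin{equation}\label{kernel}
\Sigma(x)F=\frac{\omega}{8\pi r^2}\big(3\,\omega\cdot F\omega-\tr F\big).
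\end{equation}
The kernel $\Sigma$ is odd and homogeneous of degree $-2$. We separate the contribution of the constant mode by setting
\begin{align}
\cS F(x)&=\int_{\R^3}\big[\Sigma(x-y)-\one_{|y|>|x|}\Sigma(-y)\big]F(y)\,dy,\label{defS}\\
\ell[F](r)&=r^3\int_{\us}\Sigma(r\omega)F(r\omega)\,d\omega.\label{defl}
\end{align}
For $\rho\in\{0,1,\infty\}$ we also put
\begin{equation}\label{Srho}
\begin{split}
\cS^\rho F(x)&=\int_{\R^3}\big[\Sigma(x-y)-\one_{|y|>\rho}\Sigma(-y)\big]F(y)\,dy\\
&=\cS F(x)+\int_\rho^{|x|}\ell[F](r)\,\frac{dr}r .
\end{split}
\end{equation}

\begin{lemma}\label{LemS}
The operator $\cS$ is bounded from $X_{\beta-1}$ to $X_\beta$ for $-2<\beta<1$. The same is true of $\cS^\infty$ for $-2<\beta<0$, and of $\cS^0$ for $0<\beta<1$. Moreover $\|\cS^1F\|_Z\lesssim\||x|F\|_Z$. In each of these cases $\cS^\rho F$ solves \eqref{stokesF} in $\R^3$.
\end{lemma}

\begin{proof}
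For $|x|=1$ the kernel in \eqref{defS} is $O(|x-y|^{-2})$ if $|y|\le2$, and $O(|y|^{-3})$ if $|y|\ge2$. It is therefore integrable against $|y|^{\beta-1}$ when $-2<\beta<1$. The bound for $\cS$ follows by scaling. Since $|\ell[F](r)|\lesssim r^\beta\|F\|_{X_{\beta-1}}$, the bounds for $\cS^\infty$ and $\cS^0$ follow from \eqref{Srho}. For $\cS^1$ we use
\[
\cS^1F=\cS^\infty(\one_{|y|\le1}F)+\cS^0(\one_{|y|>1}F)
\]
with $\beta=-1/2$ and $\beta=1/2$. If $F$ has compact support in $\R^3\setminus\{0\}$, then $\cS^\rho F$ differs from $\Sigma*F$ by a constant, and so solves \eqref{stokesF}. The general case follows by dominated convergence.
\end{proof}

We have $|Q_Uv|\lesssim\eps|v|/|x|$. Hence for small $\eps$ the following inverses are given by convergent Neumann series:
\begin{equation}\label{inverses}
\begin{gathered}
(I-\cS^\infty Q_U)^{-1}\ \text{on }X_{-3/4}\text{ and }X_{-1/2},\\
(I-\cS^0Q_U)^{-1}\ \text{on }X_{1/2},\qquad(I-\cS^1Q_U)^{-1}\ \text{on }Z.
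\end{gathered}
\end{equation}
The linearized equation can now be written as an evolution in $s=\log r$ for the amplitude of the constant mode.

\begin{proposition}\label{PropDyn}
Let $\eps$ be small. A field $v\in Z$ solves $\cL_Uv=0$ in $\R^3$ if and only if there is a locally Lipschitz function $\bc:\R\to\R^3$ with
\begin{equation}\label{dyn}
v(x)=\bc(\log|x|)+\cS Q_Uv(x),\qquad\frac{d\bc}{ds}=\ell[Q_Uv](e^s).
\end{equation}
For each $c\in\R^3$ there is exactly one such solution with $\bc(0)=c$, namely
\begin{equation}\label{hc}
h_c=(I-\cS^1Q_U)^{-1}c.
\end{equation}
It is smooth away from the origin, and $\|h_c-c\|_Z\lesssim\eps|c|$.
\end{proposition}

\begin{proof}
By Lemma \ref{LemS}, $\cL_Uv=0$ if and only if the field $v-\cS^1Q_Uv\in Z$ solves the homogeneous Stokes system in $\R^3$. Such a field is biharmonic and tempered, hence a polynomial. Since it lies in $Z$, it is a constant $c$. By \eqref{Srho}, the equation $v=c+\cS^1Q_Uv$ is equivalent to \eqref{dyn} with $\bc(0)=c$. The remaining claims follow from \eqref{inverses} and interior regularity.
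\end{proof}

\subsection{Local estimates and cut-offs}

We use three standard facts about the Stokes system with bounded lower order terms, see \cite{GM} and \cite[Chapters III and IV]{Galdi}. They are uniform in the scale because of \eqref{small} and \eqref{landau}. Below, $\cL$ stands for $\cL_w$ or $\cL_w^*$.

First, let $\cL v=g$ or $\cL_Uv=g$ in $D_R'$, with $R\ge2$. Then
\begin{equation}\label{interior}
\sum_{j=0}^2R^{j-2}\|\nabla^jv\|_{L^2(D_R)}+\|\nabla\varpi\|_{L^2(D_R)}\lesssim R^{-2}\|v\|_{L^2(D_R')}+\|g\|_{L^2(D_R')}.
\end{equation}

Second, let $x\in\Omega$ and $0<\rho\le|x|/2$. If $v\in H^1(\Omega\cap B_\rho(x))$ solves $\cL v=g$ and vanishes on $\partial\Omega\cap B_\rho(x)$, then
\begin{equation}\label{local}
|v(x)|\lesssim\rho^{-3/2}\|v\|_{L^2(\Omega\cap B_\rho(x))}+\rho^{1/2}\|g\|_{L^2(\Omega\cap B_\rho(x))}.
\end{equation}
This combines the Caccioppoli inequality, the $H^2$ estimate and the embedding $H^2\subset L^\infty$.

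Third, fix $\zeta\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$, and put $\zeta_R=\zeta(\cdot/R)$. Let $\mathcal B_R$ be the Bogovskii right inverse of the divergence in $D_R$. For a divergence free field $v$ with no flux through the spheres in $D_R$, define
\begin{equation}\label{cutoff}
\cC_Rv=\zeta_Rv-\mathcal B_R(v\cdot\nabla\zeta_R).
\end{equation}
This field is divergence free, equals $v$ for $|x|\le R$, and vanishes for $|x|\ge2R$. The map $\cC_R$ preserves smoothness. It is bounded in the scale invariant $H^j(D_R)$ norms for $j=0,1,2$.

Suppose that $R\ge2$ and $\cL v=g$ in $\Omega_{4R}$. Normalize $\varpi$ to have mean zero in $D_R$, and use $\zeta_R\varpi$ as the new pressure. Then \eqref{interior} gives
\begin{equation}\label{cutest}
\cL\,\cC_Rv=\tilde g\ \text{ in }\Omega,\qquad\|\tilde g\|_2\lesssim R^{-2}\|v\|_{L^2(D_R')}+\|g\|_{L^2(\Omega_{4R})},
\end{equation}
with $\tilde g$ supported in $\overline{B_{2R}}$.

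\section{Spectral properties of $\cL_U$ and proof of Theorem \ref{ThSing}}\label{sec:spec}

The following proposition defines the exponents $\nu$ and $\kappa$. Its proof occupies Sections \ref{sec:comp1} and \ref{sec:comp2}, which depend only on Section \ref{sec:dyn}.

\begin{proposition}\label{PropSpec}
Let $\eps$ be small.

(i) There are real numbers $\nu,\kappa$ such that the solutions of \eqref{dyn} satisfy $\bc(s)=e^{sM}\bc(0)$, with $M=\mathrm{diag}(-\nu,-\nu,\kappa)$. The field $h_c$ is homogeneous of degree $-\nu$ if $c\perp e$, and of degree $\kappa$ if $c\parallel e$.

(ii) We have
\begin{equation}\label{M2}
M=\frac{\eps^2}{15}\big(31\,e\otimes e-7I\big)+O(\eps^4).
\end{equation}
Thus $\nu$ and $\kappa$ satisfy \eqref{exponents}.
\end{proposition}

From now on $\eps$ is so small that $0\le\nu,\kappa\le1/4$, that $\nu>0$ if $b\ne0$, and that
\begin{equation}\label{hsize}
\tfrac12|c||x|^{-\nu}\le|h_c(x)|\le2|c||x|^{-\nu}\qquad\text{for }c\perp e.
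\end{equation}
The last inequalities follow from homogeneity and the bound $\|h_c-c\|_Z\lesssim\eps|c|$.

To solve the inhomogeneous equation we compare the inverses on the two sides of the spectrum of $M$, as in the theory of conical points \cite{Kondratiev}.

\begin{lemma}\label{LemWhole}
Let $g\in L^2(\R^3)$ be supported in $\overline{B_R}$. Then $\cL_Uz=g$ has a solution in $\R^3$ with
\begin{equation}\label{whole}
|z(x)|\lesssim R^{1/2}\|g\|_2\,\min\Big\{\Big(\frac R{|x|}\Big)^{\nu},\Big(\frac R{|x|}\Big)^{3/4}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $R=1$ and $\|g\|_2=1$. The Cauchy--Schwarz inequality shows that $\psi=\Gamma*g$ satisfies
\begin{equation}\label{psi}
|\psi(x)|\lesssim(1+|x|)^{-1},\qquad|\psi(x)-\psi(0)|\lesssim|x|^{1/2}.
\end{equation}
By \eqref{inverses} we may define
\begin{align*}
z&=(I-\cS^\infty Q_U)^{-1}\psi\in X_{-3/4}\cap X_{-1/2},\\
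z_+&=(I-\cS^0Q_U)^{-1}\big(\psi-\psi(0)\big)\in X_{1/2},
\end{align*}
with norms $\lesssim1$. This gives \eqref{whole} for $|x|\ge1$. Both fields lie in $Z$ and solve the equation with right side $g$. By Proposition \ref{PropDyn}, $z=z_++h_c$ with $|c|\lesssim1$. For $|x|\le1$, Proposition \ref{PropSpec} gives $|h_c|\lesssim|x|^{-\nu}+|x|^\kappa\lesssim|x|^{-\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThSing}]
We apply \cite[Theorem 1.1]{MT} with $q=12/5$. It states that, for small $\delta_1$, $u$ is a distributional solution in $B_2$ with the point force $b$ at the origin, and that $v=u-U$ is $O(|x|^{-1/4})$. In particular $\eps\le C\delta_1$. The point forces cancel, so $\cL_Uv=-\dv(v\otimes v)$ in $B_1$.

Let $\tilde v=\cC_{1/4}v\in Z$. Then $\cL_U\tilde v=g-\dv(\tilde v\otimes\tilde v)$ in $\R^3$, where $g$ is smooth and supported in $\overline{D_{1/4}}$. Put $\psi=\Gamma*g$. Since $\tilde v\otimes\tilde v\in X_{-1/2}$, the field
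\[
z=(I-\cS^0Q_U)^{-1}\big[\psi-\psi(0)+\cS^0(\tilde v\otimes\tilde v)\big]
\]
belongs to $X_{1/2}$. It solves $\cL_Uz=g-\dv(\tilde v\otimes\tilde v)$. Hence $\tilde v=z+h_c$ for some $c$. Splitting $c$ into its components perpendicular and parallel to $e$, we obtain \eqref{singexp}.

Conversely, let $c$ be small. Since $|h_c|\lesssim|c||x|^{-1/4}$ in $B_2$, the map
\[
z\mapsto(I-\cS^0Q_U)^{-1}\cS^0\big[\one_{B_2}(h_c+z)\otimes(h_c+z)\big]
\]
is a contraction of the ball of radius $|c|$ in $X_{1/2}$. Let $z$ be its fixed point. Then $u=U+h_c+z$ is a steady solution in $B_2$ with the point force $b$, and $|u|\lesssim(\eps+|c|)/|x|$. By interior regularity it is smooth away from the origin.
\end{proof}

\section{Steady estimates in the exterior domain}\label{sec:ext}

Let $\cV$ be the completion of $C^\infty_{c,\sigma}(\Omega)$ in the norm $\|\nabla v\|_2$. It consists of the divergence free fields $v\in L^6$ with $\nabla v\in L^2$ and $v|_{\partial\Omega}=0$, see \cite[Chapter III]{Galdi}. Put
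\[
\fa_W(v,\phi)=\int(\nabla v-Q_Wv):\nabla\phi\,dx.
\]
By Hardy's inequality $\|v/|x|\|_2\le2\|\nabla v\|_2$,
\begin{equation}\label{coercive}
|\fa_w(v,\phi)-\fa_0(v,\phi)|\le4\delta\|\nabla v\|_2\|\nabla\phi\|_2.
\end{equation}
We take $\delta\le1/8$. Then $\fa_w$ is bounded and coercive on $\cV$.

For a field $z$ which is divergence free and has no flux in $D_2$, let $z^\sharp=z-\cC_2z$. This field vanishes for $|x|\le2$ and equals $z$ for $|x|\ge4$. The next lemma shows that the body, and the difference between $w$ and $U$, only cause corrections of finite Dirichlet energy.

\begin{lemma}\label{LemGlue}
Let $g\in L^2(\Omega)$, extended by zero to $\R^3$, and suppose $\|g\|_2\le K$.

(i) Suppose that $\cL_Uz=g$ in $\R^3$ and $|z|\le K|x|^{-\nu}$. Then there is a unique $d\in\cV$ with $\cL_w(z^\sharp+d)=g$ in $\Omega$, and $\|\nabla d\|_2\lesssim K$.

(ii) Extend $w$ by zero. Suppose that $z\in H^1_{\rm loc}$, $\cL_w^*z=g$ in $\R^3$ and $|z|\le K$. Then the same conclusion holds for $\cL_w^*$.
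\end{lemma}

\begin{proof}
(i) By \eqref{interior}, $\|z\|_{H^1(D_2)}\lesssim K$. Let $\phi\in C^\infty_{c,\sigma}(\Omega)$. Testing the equation for $z$ with $\phi^\sharp$, we get
\begin{equation}\label{glue}
\fa_w(z^\sharp,\phi)-\int g\cdot\phi=\fa_w(z^\sharp,\phi)-\fa_U(z,\phi^\sharp)-\int g\cdot\cC_2\phi.
\end{equation}
The integrals over $\Omega_4$ on the right are $\lesssim K\|\phi\|_{H^1(\Omega_4)}\lesssim K\|\nabla\phi\|_2$. What remains is
\[
-\int_{|x|>4}Q_{w-U}z:\nabla\phi\,dx.
\]
By \eqref{KS}, $|Q_{w-U}z|\lesssim K|x|^{-7/4}$, which is square integrable in $\{|x|>4\}$. So \eqref{glue} defines a functional on $\cV$ of norm $\lesssim K$. The Lax--Milgram lemma gives $d$.

(ii) We argue in the same way with the transposed form. Now the contributions from $\{|x|>4\}$ cancel exactly.
\end{proof}

\begin{proposition}\label{PropLarge}
Let $v\in\cV$, $g\in L^2(\Omega)$ and $R\ge2$. Put
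\[
\mathcal N=R^{-3/2}\|v\|_{L^2(\Omega_{4R})}+R^{1/2}\|g\|_{L^2(\Omega_{4R})}.
\]
If $\cL_wv=g$ in $\Omega$, then
\begin{equation}\label{large}
|v(x)|\lesssim\Big(\frac R{|x|}\Big)^\nu\mathcal N\qquad\text{for }x\in\Omega_R.
\end{equation}
If $\cL_w^*v=g$ in $\Omega$, then $|v|\lesssim\mathcal N$ in $\Omega_R$.
\end{proposition}

\begin{proof}
Let $\tilde v=\cC_Rv\in\cV$. By \eqref{cutest} it solves the same system with a right side $\tilde g$ which is supported in $\overline{B_{2R}}$ and satisfies $R^{1/2}\|\tilde g\|_2\lesssim\mathcal N$.

\emph{Step 1: The operator $\cL_w$.} Let $z$ be the solution of $\cL_Uz=\tilde g$ from Lemma \ref{LemWhole}. Lemma \ref{LemGlue} applies with $K=CR^\nu\mathcal N$. The decay $|x|^{-3/4}$ in \eqref{whole}, together with \eqref{interior} on dyadic annuli, shows that $z^\sharp\in\cV$. By coercivity, $\tilde v=z^\sharp+d$. Also $\|d\|_6\lesssim\|\nabla d\|_2\lesssim K$.

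For $x\in\Omega_R$ we apply \eqref{local} to $\tilde v$ with $\rho=|x|/2$. This gives
\[
|v(x)|\lesssim K|x|^{-\nu}+K|x|^{-1/2}+R^{1/2}\|\tilde g\|_2\lesssim K|x|^{-\nu},
\]
which is \eqref{large}.

\emph{Step 2: The operator $\cL^*_w$.} Extend $w$ by zero. The Lax--Milgram lemma gives a solution $z\in L^6(\R^3)$ of $\cL^*_wz=\tilde g$ in $\R^3$, with
\[
\|\nabla z\|_2\lesssim\|\tilde g\|_{6/5}\lesssim R\|\tilde g\|_2.
\]
Since $w$ is bounded, $z$ solves the Stokes system with the right side $\tilde g+(\nabla z+\nabla z^T)w\in L^2$. Hence $\nabla^2z\in L^2$, and Hardy's inequality for $\nabla z$ gives
\[
\|\nabla^2z\|_2\le\|\tilde g\|_2+4\delta\|\nabla^2z\|_2.
\]
The last term can be absorbed. Therefore
\[
\|z\|_\infty\lesssim\|\nabla z\|_2^{1/2}\|\nabla^2z\|_2^{1/2}\lesssim R^{1/2}\|\tilde g\|_2\lesssim\mathcal N.
\]
We conclude as in Step 1, using part (ii) of Lemma \ref{LemGlue} and replacing $\nu$ by $0$.
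\end{proof}

The factor $(R/|x|)^\nu$ is attained by an exact solution.

\begin{proposition}\label{PropH}
There are a smooth solution $H$ of $\cL_wH=0$ in $\Omega$ with $H|_{\partial\Omega}=0$, and a radius $r_*\ge4$, such that
\begin{equation}\label{H}
|H(x)|\lesssim|x|^{-\nu}\ \text{ in }\Omega,\qquad|H(x)|\ge\tfrac14|x|^{-\nu}\ \text{ for }|x|\ge r_*.
\end{equation}
\end{proposition}

\begin{proof}
Take a unit vector $c\perp e$. Apply Lemma \ref{LemGlue} with $z=h_c$ and $g=0$, and put $H=h_c^\sharp+d$. The upper bound follows from \eqref{hsize}, $d\in L^6$ and \eqref{local}.

By \eqref{interior} applied to $H$ and to $h_c$, the fields $R^\nu d(R\,\cdot)$ with $R\ge4$ are bounded in $H^2(D_1)$. Their norms in $L^6(D_1)$ are at most $R^{\nu-1/2}\|d\|_6$, which tends to zero. The embedding $H^2(D_1)\subset C(\overline{D_1})$ is compact, so $d=o(|x|^{-\nu})$. The lower bound now follows from \eqref{hsize}.
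\end{proof}

\section{Bounds on the semigroup and proofs of Theorems \ref{ThLin} and \ref{ThNon}}\label{sec:semi}

On $L^2_\sigma$, the operator $L$ is associated with the form $\fa_w$. By \eqref{coercive}, $L$ and $L^*$ generate bounded analytic semigroups there, and $\|\nabla T(t)^*\phi\|_2\lesssim t^{-1/2}\|\phi\|_2$.

From \cite{BM} we use two facts, valid for small $\delta$. The semigroup $e^{-tL}$ is bounded and analytic on $L^4_\sigma$, and $\|\nabla T(t)^*\phi\|_{4/3}\lesssim t^{-1/2}\|\phi\|_{4/3}$. By interpolation and duality,
\begin{align}
\|T(t)a\|_p+t\|\partial_tT(t)a\|_p&\lesssim\|a\|_p,&&2\le p\le4,\label{analytic}\\
\|T(t)\dv F\|_p&\lesssim t^{-1/2}\|F\|_p,&&p=2,4.\label{divest}
\end{align}
We also use \eqref{stokesrate} for the Stokes semigroup, which we denote by $e^{-tA}$. For $0<t<2$ we set $\Theta_q(t)=t^{3/(2q)}$.

\subsection{Upper bounds}

\emph{Step 1: The pointwise bound for $2\le p\le4$.} By density we may assume $a\in L^2\cap L^p$. The field $v=T(t)a$ belongs to $\cV$ and solves $\cL_wv=g$ with $g=-\partial_tT(t)a$. By \eqref{analytic} and H\"older's inequality, for every ball $B$ of radius comparable to $\sqrt t$,
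\begin{equation}\label{ballest}
t^{-3/4}\|v\|_{L^2(\Omega\cap B)}+t^{1/4}\|g\|_{L^2(\Omega\cap B)}\lesssim t^{-\frac3{2p}}\|a\|_p.
\end{equation}
If $\sqrt t>\max\{2,|x|\}$, we apply Proposition \ref{PropLarge} with $R=\sqrt t$. Otherwise $\sqrt t\lesssim|x|$, and we apply \eqref{local} with $\rho$ comparable to $\sqrt t$. In both cases we obtain \eqref{pointwise}.

\emph{Step 2: The pointwise bound for $1\le p<2$.} Step 1, applied to the adjoint semigroup on $L^2$, gives $\|T(t)^*\phi\|_\infty\lesssim t^{-3/4}\|\phi\|_2$. We interpolate this with the $L^2$ bound and take adjoints:
\begin{equation}\label{pto2}
\|T(t)a\|_2\lesssim t^{-\frac32(\frac1p-\frac12)}\|a\|_p,\qquad1\le p\le2.
\end{equation}
Since $T(t)=T(t/2)T(t/2)$, this completes the proof of part (I) of Theorem \ref{ThLin}.

\emph{Step 3: Norm bounds for $p\le4$.} Let $q\ge p_1=\max\{p,2\}$. In $\Omega_{\sqrt t}$ we integrate \eqref{pointwise}. In the rest of $\Omega$, \eqref{pointwise} gives $|T(t)a|\lesssim t^{-3/(2p)}\|a\|_p$, and we interpolate this with the $L^{p_1}$ bound from \eqref{analytic} or \eqref{pto2}. The result is
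\begin{equation}\label{upper}
\|T(t)a\|_q\lesssim t^{-\frac3{2p}}\Theta_q(t)\|a\|_p\qquad\text{for all }t>0.
\end{equation}
Together with \eqref{divest}, it yields
\begin{equation}\label{divq}
\|T(\tau)\dv F\|_q\lesssim\tau^{-\frac12-\frac3{2p}}\Theta_q(\tau)\|F\|_p,\qquad p=2,4,\quad q\ge4.
\end{equation}

\emph{Step 4: Norm bounds for $4<p<\infty$.} Let $a\in C^\infty_{c,\sigma}(\Omega)$, $\|a\|_p=1$, $q\ge p$ and $t\ge4$. We have
\begin{equation}\label{duhamelA}
T(t)a=e^{-tA}a-\int_0^tT(\tau)\dv Q_w\big(e^{-(t-\tau)A}a\big)\,d\tau.
\end{equation}
By \eqref{stokesrate}, the first term obeys the desired bound, and $\|e^{-(t-\tau)A}a\|_\infty\lesssim(t-\tau)^{-3/(2p)}$.

Suppose that $|F|\le|w|$. Then $\|F\|_4\lesssim1$, and
\[
\|\one_{|x|<\sqrt\tau}F\|_2\lesssim\tau^{1/4},\qquad\|\one_{|x|\ge\sqrt\tau}F\|_4\lesssim\tau^{-1/8}.
\]
By \eqref{divq}, $\|T(\tau)\dv F\|_q\lesssim k(\tau)$, where $k(\tau)=\tau^{-7/8}$ for $\tau<2$ and $k(\tau)=\tau^{-1}\Theta_q(\tau)$ for $\tau\ge2$. Let $m=\max\{3/q,\nu\}$. If $m>0$, then $\Theta_q(\tau)\le(\tau/t)^{m/2}\Theta_q(t)$ for $2\le\tau\le t$, and so
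\[
\int_0^tk(\tau)(t-\tau)^{-\frac3{2p}}\,d\tau\lesssim t^{-\frac3{2p}}\Theta_q(t).
\]
If $m=0$, then $q=\infty$ and $b=0$. In this case $w\in L^2$ by \eqref{KS}. We may then take $k(\tau)=\tau^{-5/4}$ for $\tau\ge2$, and the same inequality holds. This proves the upper bound in \eqref{twosided}.

\subsection{Lower bounds}

We show that the part of $H$ at distance about $\sqrt t$ from the body rebuilds its interior part by time $t$.

\begin{proposition}\label{PropLower}
There are $N\ge2$ and $t_0$ with the following property. For each $t\ge t_0$ there is $a_t\in C^\infty_{c,\sigma}(\Omega)$, supported in $\{\sqrt t/N\le|x|\le2N\sqrt t\}$, such that $|a_t|\lesssim t^{-\nu/2}$ and
\begin{equation}\label{lower}
|T(t)a_t(x)|\ge\tfrac18|x|^{-\nu}\qquad\text{for }r_*\le|x|\le\sqrt t.
\end{equation}
\end{proposition}

\begin{proof}
For $R\ge2$ let $H_R=\cC_RH$. By \eqref{H} and \eqref{cutest}, $H_R$ lies in the domain of $L$, and
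\[
\|H_R\|_2\lesssim R^{3/2-\nu},\qquad\|LH_R\|_2\lesssim R^{-1/2-\nu}.
\]
By \eqref{interior} and the Sobolev embedding, also $|H_R|\lesssim|x|^{-\nu}$.

Let $\sqrt t\ge2N$. Put $R=N\sqrt t$, $\rho=\sqrt t/N$ and $a_t=H_R-H_\rho$. For fixed $N$, this field has the stated support and size. We have
\[
T(t)a_t=H_R-\int_0^tT(\tau)LH_R\,d\tau-T(t)H_\rho.
\]
For $|x|\le\sqrt t$ we have $H_R(x)=H(x)$. So \eqref{pointwise} with $p=2$ gives
\begin{align*}
|T(t)a_t(x)-H(x)|&\lesssim\Big(\frac{\sqrt t}{|x|}\Big)^\nu\big[t^{1/4}R^{-1/2-\nu}+t^{-3/4}\rho^{3/2-\nu}\big]\\
&=\big[N^{-1/2-\nu}+N^{-3/2+\nu}\big]|x|^{-\nu},
\end{align*}
with a constant independent of $N$. We fix $N$ large and use \eqref{H}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThLin}]
For all $p,q\in[1,\infty]$ and large $t$, Proposition \ref{PropLower} gives
\[
\|a_t\|_p\lesssim t^{\frac3{2p}-\frac\nu2},\qquad\|T(t)a_t\|_q\ge\tfrac18\big\||x|^{-\nu}\big\|_{L^q(r_*<|x|<\sqrt t)}\gtrsim t^{-\frac\nu2}\Theta_q(t).
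\]
This is the lower bound in \eqref{twosided}.
\end{proof}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem \ref{ThNon}]
\emph{Step 1: Linear bounds.} Let $a\in L^{p,\infty}$ with $1<p<4$. Splitting $a$ at the height $t^{-3/(2p)}\|a\|_{L^{p,\infty}}$, we write $a=a_1+a_2$ with
\[
t^{-3/2}\|a_1\|_1+t^{-3/8}\|a_2\|_4\lesssim t^{-\frac3{2p}}\|a\|_{L^{p,\infty}}.
\]
Hence \eqref{pointwise}, and \eqref{upper} with $q=8$, remain true with $\|a\|_{L^{p,\infty}}$ on the right. Note that $\Theta_8(t)=t^{3/16}$, because $\nu\le1/4$.

\emph{Step 2: Existence and the upper bound.} Put $\alpha=\frac3{2p}-\frac12$. Since $7/4\le p\le3$, we have $0\le\alpha<3/8$. Let $Y$ be the space of $u\in C((0,\infty);L^8)$ with finite norm
\[
\|u\|_Y=\sup_{t>0}t^{5/16}(1+t)^\alpha\|u(t)\|_8.
\]
By Step 1, $\|T(\cdot)a\|_Y\lesssim\|a\|_*$. A mild solution is a solution of
\begin{equation}\label{mild}
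u(t)=T(t)a-\int_0^tT(t-\tau)\dv(u\otimes u)(\tau)\,d\tau.
\end{equation}
For $u,v\in Y$ we have $\|(u\otimes v)(\tau)\|_4\le\tau^{-5/8}(1+\tau)^{-\alpha}\|u\|_Y\|v\|_Y$. As $5/8+\alpha<1$,
\begin{equation}\label{beta}
\int_0^t(t-\tau)^{-\beta}\tau^{-5/8}(1+\tau)^{-\alpha}\,d\tau\lesssim t^{\frac38-\beta}(1+t)^{-\alpha}\qquad\text{for }0\le\beta<1.
\end{equation}
By \eqref{divq}, $\|T(\tau)\dv F\|_8\lesssim\tau^{-11/16}\|F\|_4$. Using \eqref{beta} with $\beta=11/16$, we see that the bilinear term in \eqref{mild} is bounded on $Y$. For small $\|a\|_*$, the contraction principle gives a solution with $\|u\|_Y\lesssim\|a\|_*$, unique in a small ball of $Y$.

By \eqref{divest} and \eqref{pointwise},
\[
|T(\tau)\dv F(x)|\lesssim\tau^{-7/8}\Big(1+\frac{\sqrt\tau}{|x|}\Big)^\nu\|F\|_4.
\]
Now \eqref{beta} with $\beta=7/8$ gives, for $t\ge1$,
\begin{equation}\label{quadratic}
|u(x,t)-T(t)a(x)|\lesssim t^{-\frac3{2p}}\Big(1+\frac{\sqrt t}{|x|}\Big)^\nu\|a\|_*^2.
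\end{equation}
Together with Step 1, this proves \eqref{nonupper}.

\emph{Step 3: The lower bound.} Let $\Lambda>\max\{4N^4,t_0,4r_*^2\}$. With the fields of Proposition \ref{PropLower}, put
\[
t_k=\Lambda^k,\qquad\phi_k=t_k^{-\frac3{2p}+\frac\nu2}a_{t_k},\qquad a_*=\sum_{k\ge1}\phi_k.
\]
The supports of the $\phi_k$ are disjoint. Hence $a_*$ is smooth and $|a_*|\lesssim|x|^{-3/p}$, so that $\|a_*\|_*<\infty$. The series converges in $L^4_\sigma$, because
\[
\|\phi_j\|_{q}\lesssim t_j^{\frac32(\frac1q-\frac1p)},\qquad1\le q\le\infty.
\]
Let $r_*\le|x|\le\sqrt{t_k}$, and put $E_k(x)=t_k^{-3/(2p)}(\sqrt{t_k}/|x|)^\nu$. By \eqref{lower}, $|T(t_k)\phi_k(x)|\ge E_k(x)/8$. For the other terms we use \eqref{pointwise}, with the $L^1$ norm if $j<k$ and with the $L^4$ norm if $j>k$. Both $\frac32(1-\frac1p)$ and $\frac32(\frac1p-\frac14)$ are at least $\frac18$, so
\[
|T(t_k)\phi_j(x)|\lesssim\Lambda^{-|j-k|/8}E_k(x),
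\]
with a constant independent of $\Lambda$. Fix $\Lambda$ so large that $|T(t_k)a_*(x)|\ge E_k(x)/16$. By \eqref{quadratic}, the solution with $a=\eta a_*$ satisfies
\[
|u(x,t_k)|\ge\Big(\frac\eta{16}-C\eta^2\Big)E_k(x).
\]
For small $\eta$, restricting to $r_*\le|x|\le2r_*$ gives the first inequality in \eqref{nonlower}. The second follows from \eqref{nonupper}.
\end{proof}

\section{Computation of the perturbed eigenvalues (I): symmetries}\label{sec:comp1}

In this section we prove part (i) of Proposition \ref{PropSpec}. We allow negative $\eps$ in \eqref{landau}.

\subsection{Dilations}
Since $\Sigma$ has degree $-2$ and $U$ has degree $-1$, the maps $v\mapsto\cS Q_Uv$ and $v\mapsto\ell[Q_Uv]$ commute with dilations. Thus if $(v,\bc)$ solves \eqref{dyn}, so does $(v(e^s\,\cdot),\bc(\cdot+s))$. By the uniqueness in Proposition \ref{PropDyn},
\begin{equation}\label{flow}
h_c(e^sx)=h_{\bc(s)}(x),\qquad c=\bc(0).
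\end{equation}
It follows that the linear maps $\bc(0)\mapsto\bc(s)$ form a continuous one-parameter group. So $\bc(s)=e^{sM}c$ for a real matrix $M$. By \eqref{flow}, $h_c$ is homogeneous of degree $\mu$ whenever $Mc=\mu c$. Evaluating \eqref{dyn} at $s=0$, we find
\begin{equation}\label{Mformula}
Mc=\ell[Q_Uh_c](1).
\end{equation}

\subsection{Rotations and reflections}
For $G\in O(3)$ let $(G\cdot v)(x)=Gv(G^{-1}x)$. The kernel \eqref{kernel} is equivariant. Hence, if $(v,\bc)$ solves \eqref{dyn} for $U$, then $(G\cdot v,G\bc)$ solves it for $G\cdot U$. The matrix belonging to $G\cdot U$ is therefore $GMG^{-1}$.

If $Ge=e$, then $G\cdot U=U$. So $M$ commutes with all rotations and reflections that fix $e$, which forces $M=\mathrm{diag}(-\nu,-\nu,\kappa)$. This proves (i).

The choice $G=-I$ replaces $\eps$ by $-\eps$ in \eqref{landau}. Hence $M$ is an even function of $\eps$. It is also analytic in $\eps$, by \eqref{hc} and \eqref{Mformula}, and it vanishes at $\eps=0$. Consequently
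\begin{equation}\label{even}
M=\eps^2M_2+O(\eps^4).
\end{equation}

\section{Computation of the perturbed eigenvalues (II): the second order term}\label{sec:comp2}

It remains to find $M_2$. Let $\langle\cdot\rangle$ denote the mean over $\us$. By \eqref{kernel} and \eqref{defl},
\begin{equation}\label{lformula}
\ell[Q_Wv](1)=\big\langle\omega\,J(W,v)\big\rangle,\qquad J(W,v)=3(W\cdot\omega)(v\cdot\omega)-W\cdot v.
\end{equation}
Expanding \eqref{landau}, we get $U=\eps U_1+\eps^2U_2+O(\eps^3)$ in $X_{-1}$, where
\begin{equation}\label{U12}
U_1=\frac2r(e+\xi\omega),\qquad U_2=\frac1r\big(2\xi e+(4\xi^2-2)\omega\big).
\end{equation}
Fix $c\in\R^3$, and write $\chi=c\cdot\omega$ and $c_3=c\cdot e$. By \eqref{hc},
\[
h_c=c+\eps\,\cS^1Q_{U_1}c+O(\eps^2)\qquad\text{in }Z.
\]
Since $U_1$ is even, $\langle\omega J(U_1,c')\rangle=0$ for every constant vector $c'$.

\emph{Step 1: The first corrector.} Let $\Phi=\frac12(3re-x_3x/r)$. We have
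\[
\Delta r=\frac2r,\qquad\Delta\frac{x_3x}r=\frac{2e-4\xi\omega}r,\qquad\dv(re)=\xi,\qquad\dv\frac{x_3x}r=3\xi.
\]
Hence $\Delta\Phi=U_1$ and $\dv\Phi=0$ in $\R^3$. Since $\dv Q_{U_1}c=c\cdot\nabla U_1$, the bounded field
\begin{equation}\label{v1}
v_1=c\cdot\nabla\Phi=\tfrac12\big(3\chi e-c_3\omega-\xi c+\xi\chi\omega\big)
\end{equation}
solves \eqref{stokesF} with $F=Q_{U_1}c$ and zero pressure. As in the proof of Proposition \ref{PropDyn}, it differs from $\cS^1Q_{U_1}c$ by a constant vector. This constant does not contribute to \eqref{Mformula} at order $\eps^2$, by the parity observation above. Therefore
\begin{equation}\label{M2formula}
M_2c=\big\langle\omega\,[J(U_1,v_1)+J(U_2,c)]\big\rangle.
\end{equation}

\emph{Step 2: The term $J(U_1,v_1)$.} From \eqref{v1},
\[
v_1\cdot\omega=\tfrac12(3\xi\chi-c_3),\qquad v_1\cdot e=\tfrac12\big(3\chi-2\xi c_3+\xi^2\chi\big).
\]
On $\us$ we have $U_1\cdot\omega=4\xi$ and $U_1\cdot v_1=2\,v_1\cdot e+2\xi\,v_1\cdot\omega$. Thus
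\begin{equation}\label{J1}
J(U_1,v_1)=10\xi\,v_1\cdot\omega-2\,v_1\cdot e=14\xi^2\chi-3\chi-3\xi c_3.
\end{equation}

\emph{Step 3: The term $J(U_2,c)$.} On $\us$ we have $U_2\cdot\omega=6\xi^2-2$ and $U_2\cdot c=2\xi c_3+(4\xi^2-2)\chi$. Thus
\begin{equation}\label{J2}
J(U_2,c)=14\xi^2\chi-4\chi-2\xi c_3.
\end{equation}

\emph{Step 4: Averaging.} We use the moments
\[
\langle\omega\chi\rangle=\tfrac13c,\qquad\langle\omega\xi\rangle=\tfrac13e,\qquad\langle\omega\xi^2\chi\rangle=\tfrac1{15}(c+2c_3e).
\]
Inserting \eqref{J1} and \eqref{J2} in \eqref{M2formula}, we obtain
\[
M_2c=\frac{28}{15}(c+2c_3e)-\frac73c-\frac53c_3e=\frac1{15}\big(31\,c_3e-7c\big).
\]
With \eqref{even}, this proves \eqref{M2}. The eigenvalue of $M_2$ is $-7/15$ on the plane perpendicular to $e$, and $24/15=8/5$ on the line through $e$. The proof of Proposition \ref{PropSpec} is complete.

\end{document}
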